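# Shiraishi's duality conjecture and the non-stationary difference equations of affine Laumon spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every rank, Shiraishi's bispectral duality, Poincaré duality and evaluation conjectures for the non-stationary Ruijsenaars function. We also prove the difference equation conjectured for it by Langmann, Noumi and Shiraishi. The dualities follow from a new closed formula in which both are manifest, and they extend to identities of meromorphic functions. Finally, we prove the conjecture of Awata, Hasegawa, Kanno, Ohkawa, Shakirov, Shiraishi and Yamada that the affine Laumon partition function with fundamental matter solves their $\widehat{\mathfrak{gl}}_N$ equation. The main tool is a group homomorphism that turns operator identities valid for all $\mathfrak{gl}_n$ into identities for $\widehat{\mathfrak{gl}}_N$.

## 1. Introduction

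### 1.1. Previous results

Fukuda, Ohkubo and Shiraishi [FOS1] based their duality formula for the refined topological vertex on the asymptotically free Macdonald function. Suitably normalized, this function is symmetric in its position and spectral variables, and invariant under $t\mapsto q/t$ [NS].

Shiraishi [S] introduced its affine analogue, the *non-stationary Ruijsenaars function*. It is the generating function of the equivariant $\chi_y$-genera of affine Laumon spaces. He conjectured that both symmetries persist [S, Conj. 1.5], and he conjectured an evaluation formula [S, Conj. 1.9]. The finite theory rests on Macdonald's difference operator, but no equation was known for the affine function. One was conjectured in [LNS, §4.2]. For the companion partition function with fundamental matter, an equation generalizing Shakirov's [Sha] was conjectured in [A3, Conj. 1.6].

The best previous results known to me are as follows.

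* In finite type, the dualities are proved in [NS] and the equation in [LNS, Prop. 4.2].
* For $N=1$ the function is an infinite product [CNO, RW].
* For one special value of the non-stationary parameter $\kappa$, a transformation exchanging the two sets of variables is proved in [FOS2].
* Di Francesco and Kedem [DK2] proved the non-stationary equation in the Toda limit $t\to0$.
* Koroteev [K] treats Shiraishi's separate conjecture on the stationary limit $\kappa\to1$. We do not address that limit.
* The equation with fundamental matter is proved for $N=2$ in [A2]. For $N=3,4,5$ it was checked to low order in [A3].

We prove all the conjectures of the second paragraph for every $N$, with all parameters free.

### 1.2. Notation

Fix $N\ge1$. Write $(z)_n=(z;q)_n$, and regard $(z)_\infty$ as a power series over $\mathbb Q(q)$. Let $X_k,S_k$ ($k\in\mathbb Z/N$) be indeterminates. For integers $i\le j$ put
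$$x_j/x_i=X_i\cdots X_{j-1},\qquad s_j/s_i=S_i\cdots S_{j-1},$$
and set $p=X_1\cdots X_N$ and $\kappa=S_1\cdots S_N$. The symbol $\prod'_{i<j}$ denotes the product over $1\le i\le N$, $j>i$.

Let $\Theta$ be the set of arrays $\theta=(\theta_{ik})_{i<k}$ of nonnegative integers such that $\theta_{i+N,k+N}=\theta_{ik}$, and $\theta_{ik}=0$ for $k-i$ large. Put
$$m_{ik}=\sum_{l>k}\theta_{il}\quad(i\le k),\qquad \mu_k(\theta)=\sum_{i\le k}m_{ik}.$$
Then $X^{\mu(\theta)}=\prod'_{i<k}(x_k/x_i)^{\theta_{ik}}$. For a finitely supported $\eta=(\eta_i)_{i<k}$ set
$$r_k(\eta|s)=\prod_{i<j\le k}\frac{(ts_j/s_i)_{\eta_i}}{(qs_j/s_i)_{\eta_i}}\ \prod_{i\le j<k}\frac{(q^{1-\eta_j}s_j/ts_i)_{\eta_i}}{(q^{-\eta_j}s_j/s_i)_{\eta_i}}. \tag{1}$$
The non-stationary Ruijsenaars function is
$$f(X|S)=\sum_{\theta\in\Theta}c(\theta|S)X^{\mu(\theta)},\qquad c(\theta|S)=\prod_{k=1}^N r_k\big(\theta_{\bullet k}\,\big|\,(q^{-m_{ik}}s_i)_{i\le k}\big). \tag{2}$$
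We expand it in $\mathbb Q(q,t)[[X,S]]$. By [LNS, Thm. 3.2] this is Shiraishi's function. His $px_{k+1}/x_k$, $\kappa s_{k+1}/s_k$ and $t$ are our $X_k$, $S_k$ and $q/t$.

Define
$$C(X)={\prod_{i<j}}'\frac{(qx_j/tx_i)_\infty}{(qx_j/x_i)_\infty},\qquad w(X)={\prod_{i<j}}'\frac{(x_j/x_i)_\infty}{(tx_j/x_i)_\infty},$$
$$W(X)=\frac{w(X)}{C(X)}={\prod_{i<j}}'\frac{(x_j/x_i)_\infty\,(qx_j/x_i)_\infty}{(tx_j/x_i)_\infty\,(qx_j/tx_i)_\infty}=\sum_\mu W_\mu X^\mu .$$
Shiraishi's normalized function is $\varphi(X|S)=C(X)f(X|S)$. The affine Cartan form is
$$(\mu,\nu)=\sum_{k\in\mathbb Z/N}(\mu_{k-1}-\mu_k)(\nu_{k-1}-\nu_k),\qquad Q(\mu)=\tfrac12(\mu,\mu)\in\mathbb Z_{\ge0}.$$
For a third set of variables $Y$, let $\langle\cdot\rangle$ be the continuous map, linear over series in $X,S$, given by
$$\langle Y^\mu\rangle=q^{Q(\mu)}X^\mu S^\mu .$$

### 1.3. Results

**Theorem A (non-stationary equation).**
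$$f(X|S)=\big\langle f(X|Y)\,w(Y)\,f(Y|S)\big\rangle. \tag{3}$$

To write this in operator form, put $s_i=t^{N-i}q^{\lambda_i}$ for $1\le i\le N$. Let $\Delta=\sum_i(x_i\partial_{x_i}+(N-i)\log_qt)^2$, and let $T_{\kappa,p}$ be the shift $p\mapsto\kappa p$. Then $q^{\Delta/2}T_{\kappa,p}$ multiplies $x^\lambda X^\mu$ by $\varepsilon q^{Q(\mu)}S^\mu$, where $\varepsilon=q^{\frac12\sum_i(\log_qs_i)^2}$. So (3) says that $x^\lambda f$ is an eigenfunction, with eigenvalue $\varepsilon$, of
$$\mathcal T=\sum_{\theta\in\Theta}X^{\mu(\theta)}\,q^{\Delta/2}\,T_{\kappa,p}\,c(\theta|X)\,w(X).$$
This is the conjecture of [LNS, §4.2].

**Theorem B (closed formula and dualities).** *Let $\gamma=(a_\gamma,b_\gamma)$ run over the pairs of coprime positive integers. Then*
$$\varphi(X|S)=\sum_{(\mu_\gamma)}q^{\frac12\sum_{\gamma,\gamma'}\min(a_\gamma b_{\gamma'},\,a_{\gamma'}b_\gamma)\,(\mu_\gamma,\mu_{\gamma'})}\prod_\gamma W_{\mu_\gamma}X^{a_\gamma\mu_\gamma}S^{b_\gamma\mu_\gamma}, \tag{4}$$
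*where the sum is over families of vectors $\mu_\gamma\in\mathbb Z_{\ge0}^N$, almost all zero. Consequently:*

1. *(Bispectral duality.) $\varphi(X|S)=\varphi(S|X)$.*
2. *(Poincaré duality.) $\varphi$ is invariant under $t\mapsto q/t$.*
3. *(Evaluation.) In $\mathbb Q(q)((t^{-1}))[[S]]$,*
$$f(t^{-1},\dots,t^{-1}|S)=\frac{(q/t)_\infty^N\,C(S)}{(\kappa;\kappa)_\infty}.$$

**Theorem C (meromorphic continuation).** *Let $q,t\in\mathbb C^*$ with $|q|<1$. Put*
$$r_0=\min(1,|t|^{-1},|t/q|),\qquad P(X)={\prod_{i<j,\ j\not\equiv i\ (N)}}^{\!\!\!\!\prime}\ (qx_j/x_i)_\infty .$$
*Then the power series $P(X)P(S)\varphi(X|S)$ converges for all $X,S\in\mathbb C^N$ with $|p|<1$, $|\kappa|<1$ and $|p\kappa|<r_0^N$.*

In particular, for $|q|\le|t|\le1$ both dualities are identities of meromorphic functions on the whole domain $|p|,|\kappa|<1$.

For the last result, let $\psi(Z_1,\dots,Z_N)$ be the affine Laumon partition function with fundamental masses $d_k,\bar d_k$. Its definition is recalled in §6.1. Put $\vartheta_k=Z_k\partial_{Z_k}$, and let $:\ :$ move all $\vartheta$'s to the right. Following [A3], define $\mathsf TZ^\mu=S^\mu Z^\mu$ and
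$$\mathcal A_L^{-1}={:}\prod_{k=1}^N\frac1{(Z_kq^{\vartheta_{k-1}-\vartheta_k})_\infty}{:}\,,\qquad \mathcal A_C=\prod_{k=1}^N\frac1{(d_kZ_k)_\infty(\bar d_kZ_k)_\infty},$$
$$\mathcal A_R={:}\prod_{k=1}^N(d_k\bar d_kZ_kq^{\vartheta_k-\vartheta_{k-1}})_\infty{:}\,.$$

**Theorem D (Conjecture 1.6 of [A3]).**
$$q^{Q(\vartheta)/2}\,\mathcal A_L\mathcal A_C\mathcal A_R\,q^{Q(\vartheta)/2}\,\mathsf T\,\psi=\psi .$$

Apart from $q$-binomial identities, the proofs use two published results. One is the finite-type case of (3), stated as (8) below. The other is [S, Prop. 1.8], which is needed only for the evaluation formula.

Equation (3) is an analogue of the Cherednik–Macdonald–Mehta identity and has the shape of the $q$-KZB heat equation of [FV]. Formula (4) comes from an ordered product over slopes, of the kind familiar from [KS].

## 2. The folding homomorphism

### 2.1. Two algebras

We first work on an infinite chain. Let $x_i^{\pm1},s_i^{\pm1}$ ($i\in\mathbb Z$) satisfy $s_ix_j=q^{\delta_{ij}}x_js_i$, with all other pairs commuting. Let $u_i,\bar u_i$ be central. We use one of two alphabets of *letters*, indexed by $k\in\mathbb Z$:

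* **(I)** $X_k=x_{k+1}/x_k$ and $S_k=s_{k+1}/s_k$;
* **(II)** $Z_k=X_ks_k$, $\ S_k$, $\ d_k=u_k/s_k$ and $\bar d_k=\bar u_k/s_k$.

We identify a commutative monomial $a$ in the letters with the operator obtained by writing all $x$'s to the left of all $s$'s. Let $\mathbf x(a)$ and $\mathbf s(a)$ be its exponent vectors in $x$ and $s$. The operator product is then
$$a*b=q^{\mathbf s(a)\cdot\mathbf x(b)}\,ab. \tag{5}$$

Give each letter degree one. Let $A$ be the $*$-algebra of series whose homogeneous components are polynomials in the letters. For a finite interval $I=[i,j]$, let $A_I$ consist of the series in the letters of index $i\le k<j$. These involve only the $x_l,s_l$ with $l\in I$. Hence $A_I$ and $A_J$ commute when $I\cap J=\emptyset$. Let $\sigma$ be the automorphism that adds $N$ to all indices.

Let $\bar A$ be the space of power series in letters indexed by $\mathbb Z/N$. Give it the product (5), with exponent vectors in $\mathbb Z^{\mathbb Z/N}$. If $a\mapsto\bar a$ denotes reduction of indices, then
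$$\mathbf s(\bar a)\cdot\mathbf x(\bar b)=\sum_{n\in\mathbb Z}\mathbf s(a)\cdot\mathbf x(\sigma^nb).$$
Define a degree-preserving linear map $\pi:A\to\bar A$ on monomials by
$$\pi(a)=q^{\omega(a)}\bar a,\qquad \omega(a)=\sum_{n>0}\mathbf s(a)\cdot\mathbf x(\sigma^na).$$
This map is not multiplicative, but it has the following two properties.

**Lemma 1.**

1. *$\pi(a*b)=\pi(b*\sigma a)$ for all $a,b\in A$.*
2. *If $a\in A_I$, $b\in A_J$ and $\max J<\min I$, then $\pi(a*b)=\pi(a)*\pi(b)$.*

*Proof.* For monomials we have $\pi(a*b)=q^{\omega(a)+\omega(b)+z}\,\bar a\bar b$, where
$$z=\sum_{n\ge0}\mathbf s(a)\cdot\mathbf x(\sigma^nb)+\sum_{n>0}\mathbf s(b)\cdot\mathbf x(\sigma^na).$$
Replacing $(a,b)$ by $(b,\sigma a)$ interchanges the two sums, which proves (1). In case (2) the second sum vanishes, and $\mathbf s(a)\cdot\mathbf x(\sigma^nb)=0$ for $n<0$. Thus $z=\mathbf s(\bar a)\cdot\mathbf x(\bar b)$. ∎

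### 2.2. Factorizing families

Write $a|_k$ for the result of setting all letters of index $k$ to zero. The map $a\mapsto a|_k$ is a $*$-homomorphism.

A *factorizing family* $F$ assigns to each finite interval $I$ an element $F_I\in A_I$ with constant term $1$, such that
$$\sigma F_I=F_{I+N},\qquad F_{[i,j]}\big|_k=F_{[i,k]}*F_{[k+1,j]}\quad(i\le k<j).$$
The algebras of disjoint intervals commute. So factorizing families form a group under $(F*G)_I=F_I*G_I$.

**Theorem 2.** *For every factorizing family $F$, the limit*
$$\widehat F=\lim_{L\to\infty}\pi\big(F_{[-L,0]}^{-1}*F_{[-L,N]}\big)\in\bar A$$
*exists, and $\widehat{F*G}=\widehat F*\widehat G$.*

*Proof.* Fix $d$, work modulo terms of degree greater than $d$, and take $L>N+2d$. Put
$$U^F_L=F_{[-L,0]}^{-1}*F_{[-L,N]}.$$
For $-L\le k<0$, factorization gives $U_L^F|_k=U^F_{-k-1}$. A monomial of degree at most $d$ omits some index $k\in[-d-1,-1]$. Its coefficient in $U^F_L$ therefore equals its coefficient in $U^F_{-k-1}$. Hence $U^F_L$ is independent of $L$ and lies in $A_{[-d,N]}$. In particular the limit exists.

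Next put $V_L=G_{[-L,N]}*G_{[N-L,N]}^{-1}$. For $N-L\le k<N$ we have
$$V_L|_k=G_{[-L,k]}*G_{[N-L,k]}^{-1}\in A_{[-L,k]}.$$
By the same argument $V_L\in A_{[-L,\,N-L+d]}$. This interval lies strictly to the left of $[-d,N]$.

Now $U_L^{F*G}=G_{[-L,0]}^{-1}*U_L^F*G_{[-L,N]}$. The two parts of Lemma 1 give
$$\pi(U_L^{F*G})=\pi(U_L^F*V_L)=\pi(U_L^F)*\pi(V_L).$$
The case $F=1$ shows that $\pi(V_L)=\pi(U_L^G)$, and the theorem follows. ∎

### 2.3. Computing folds

Consider a factorizing family of the form
$$F_{[i_0,j_0]}=R_{i_0+1}*\cdots*R_{j_0},\qquad R_k=\sum_{\eta}\ \prod_i(x_k/x_i)^{\eta_i}\ \mathsf r_k(\eta|s). \tag{6}$$
Here $\eta$ runs over the nonnegative integer vectors supported on $[i_0,k-1]$. We assume that the weights $\mathsf r_k$ are independent of $i_0$, compatible with $\sigma$, and involve no $s_i$ with $i>k$. They may involve the central variables. Each summand is assumed to be a power series in the letters.

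**Lemma 3.** *For such a family,*
$$F_I=\sum_\theta\prod_{k\in I}\Big[\prod_i(x_k/x_i)^{\theta_{ik}}\ \mathsf r_k\big(\theta_{\bullet k}\,|\,(q^{-m_{ik}}s_i)_i\big)\Big],$$
*where the products are commutative and $\theta$ runs over the arrays supported on $I\times I$. The fold $\widehat F$ is given by the same expression, with $\theta\in\Theta$, with $1\le k\le N$, and with the indices of letters reduced modulo $N$.*

*Proof.* The term of $R_l$ with $\eta=\theta_{\bullet l}$ has $x$-exponent $\beta_l=\sum_i\theta_{il}(\epsilon_l-\epsilon_i)$, where the $\epsilon_i$ are unit vectors. Moving all $x$'s to the left replaces $s$ in $\mathsf r_k$ by $q^{\sum_{l>k}\beta_l}s$. For $i\le k$, the $i$-th entry of $\sum_{l>k}\beta_l$ is $-m_{ik}$. This proves the first formula.

We have $U_L^F=R_1*\cdots*R_N$. As $L\to\infty$, its terms are indexed by the columns $1,\dots,N$ of an arbitrary $\theta\in\Theta$. Ordering the product shifts the argument of $\mathsf r_k$ by $\sum_{k<l\le N}\beta_l$. Applying $\pi$ shifts it further by
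$$\sum_{n>0}\sigma^n(\beta_1+\dots+\beta_N)=\sum_{l>N}\beta_l .$$
The total shift is again $\sum_{l>k}\beta_l$. ∎

On the infinite chain, define $(\mu,\nu)$ and $Q$ as in §1.2, with the sum taken over $\mathbb Z$. On both $A$ and $\bar A$ define
$$\mathsf g(a)=q^{Q(\mu)}S^\mu a,$$
where $\mu$ is the exponent of $X$ (alphabet I) or of $Z$ (alphabet II) in the monomial $a$. For alphabet I define also
$$\mathsf e(X^\mu S^\nu)=q^{Q(\nu)}X^{\mu+\nu}S^\nu .$$

**Lemma 4.** *The maps $\mathsf g$ and $\mathsf e$ are $*$-homomorphisms. They preserve factorizing families and commute with $F\mapsto\widehat F$.*

*Proof.* Multiplicativity follows from $\mathbf s(S^\nu)\cdot\mathbf x(X^\mu)=(\nu,\mu)$ and $Q(\mu+\nu)=Q(\mu)+Q(\nu)+(\mu,\nu)$. Both maps preserve each $A_I$, and they commute with $\sigma$ and with $|_k$.

It remains to show that they commute with $\pi$. Put $\mu^+=\sum_{n>0}\sigma^n\mu$. Multiplying $a$ by $S^\mu$ adds $(\mu,\mu^+)$ to $\omega(a)$. Multiplying $X^\mu S^\nu$ by $X^\nu$ adds $(\nu,\nu^+)$. Both claims now follow from
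$$Q(\bar\mu)=\tfrac12\sum_{n\in\mathbb Z}(\mu,\sigma^n\mu)=Q(\mu)+(\mu,\mu^+).\qquad∎$$

## 3. Proof of Theorem A

We use alphabet I. On monomials one checks that, in $A_I$ and in $\bar A$,
$$\big\langle a(X|Y)\,b(Y)\,c(Y|S)\big\rangle=\mathsf e\big(a(X|S)\big)*\mathsf g\big(b(X)\big)*\mathsf g\big(c(X|S)\big). \tag{7}$$
Indeed, if the three $Y$-exponents are $\mu_1,\mu_2,\mu_3$, the power of $q$ on both sides is $Q(\mu_1+\mu_2+\mu_3)$.

Let $F_I$ be the product (6) with the weights (1). Its expansion, as in Lemma 3, is the asymptotically free Macdonald function of $\mathfrak{gl}_{|I|}$. This is the function $p_{|I|}$ of [FOS1] and $f_{|I|}$ of [LNS].

The family $F$ is factorizing. Setting $X_k=0$ leaves only the arrays with $\theta_{ij}=0$ for $i\le k<j$. For these arrays, the coefficient is the product of the coefficients of the two blocks, and it does not involve $S_k$. By Lemma 3, $\widehat F=f$.

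The family
$$w_I=\prod_{i<j\text{ in }I}\frac{(x_j/x_i)_\infty}{(tx_j/x_i)_\infty}$$
is also factorizing, and its fold is $w$.

We now use [LNS, Prop. 4.2]. For $I=[1,n]$, $s_i=t^{n-i}q^{\lambda_i}$ and $\Delta=\sum_i(x_i\partial_{x_i}+(n-i)\log_qt)^2$, it states that
$$\sum_\theta X^{\mu(\theta)}\,q^{\Delta/2}\,c_I(\theta|X)\,w_I(X)\,x^\lambda F_I(X|S)=q^{\frac12\sum_i(\log_qs_i)^2}\,x^\lambda F_I(X|S).$$
Here $c_I(\theta|S)$ is the coefficient attached to $\theta$ in $F_I$. Evaluating $q^{\Delta/2}$ on monomials and using (7), this becomes
$$F_I=\big\langle F_I(X|Y)\,w_I(Y)\,F_I(Y|S)\big\rangle=\mathsf e(F_I)*\mathsf g(w_I)*\mathsf g(F_I). \tag{8}$$

By translation, (8) holds for every interval, so it is an identity of factorizing families. Theorem 2 and Lemma 4 give
$$f=\mathsf e(f)*\mathsf g(w)*\mathsf g(f)\quad\text{in }\bar A.$$
By (7), this is (3). ∎

## 4. Proof of Theorem B

Multiplying (3) by $C(X)$ gives
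$$\varphi=\big\langle\varphi(X|Y)\,W(Y)\,\varphi(Y|S)\big\rangle=\mathsf e(\varphi)*\mathsf g(W)*\mathsf g(\varphi). \tag{9}$$

**Uniqueness.** Let $\mathfrak j\subset\bar A$ be the ideal of series all of whose monomials $X^\mu S^\nu$ have $\mu\ne0$ and $\nu\neq0$. From (1),
$$c(\theta|0)={\prod_{i<k}}'\ \frac{(t)_{\theta_{ik}}}{(q)_{\theta_{ik}}}\,(q/t)^{\theta_{ik}}.$$
The $q$-binomial theorem then gives $f(X|0)=C(X)^{-1}$. Also $f(0|S)=1$. Hence $\varphi\in1+\mathfrak j$.

Equation (9) has at most one solution in $1+\mathfrak j$. Indeed, $\mathsf e$ and $\mathsf g$ strictly raise the degree of every monomial in $\mathfrak j$. So two solutions that agree below degree $d$ also agree in degree $d$.

**The solution.** Put
$$W_{a,b}=\sum_\mu W_\mu\,q^{abQ(\mu)}X^{a\mu}S^{b\mu}.$$
From the definitions,
$$\mathsf g(W)=W_{1,1},\qquad \mathsf e(W_{a,b})=W_{a+b,b},\qquad \mathsf g(W_{a,b})=W_{a,a+b}.$$
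Let $\Pi$ be the $*$-product of the $W_{a,b}$ over all coprime positive pairs, ordered from left to right by increasing slope $b/a$. Since $W_{a,b}-1$ lies in $\mathfrak j$ and has order at least $a+b$, the product is well defined and lies in $1+\mathfrak j$.

The map $(a,b)\mapsto(a+b,b)$ is an order-preserving bijection from all such pairs onto those of slope less than $1$. The map $(a,b)\mapsto(a,a+b)$ is one onto those of slope greater than $1$. Therefore $\Pi=\mathsf e(\Pi)*W_{1,1}*\mathsf g(\Pi)$. By uniqueness, $\varphi=\Pi$.

When $\Pi$ is expanded using (5), the exponent of $q$ is
$$\sum_\gamma a_\gamma b_\gamma Q(\mu_\gamma)+\sum_{\gamma<\gamma'}b_\gamma a_{\gamma'}(\mu_\gamma,\mu_{\gamma'}).$$
The relation $\gamma<\gamma'$ means $b_\gamma a_{\gamma'}<a_\gamma b_{\gamma'}$. So this is the exponent in (4), and (4) is proved.

**The dualities.** The involution $(a,b)\mapsto(b,a)$ preserves the exponent in (4) and exchanges $X$ with $S$. This proves (1). The parameter $t$ enters (4) only through $W$, which is invariant under $t\mapsto q/t$. This proves (2).

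**The evaluation.** In (1), positive powers of $t$ occur only through $ts_j/s_i$ with $j>i$. So the coefficient of $X^\mu S^\nu$, in $f$ and in $\varphi$, is a Laurent polynomial in $t$ of degree at most $|\nu|$. We may therefore substitute $X=\tau:=(t^{-1},\dots,t^{-1})$ in bispectral duality. This gives
$$C(\tau)f(\tau|S)=C(S)f(S|\tau)\quad\text{in }\mathbb Q(q)((t^{-1}))[[S]].$$
The denominators of $c(\theta|X)$ do not involve $t$. Hence on the right, substituting in the Taylor series agrees with substituting in the rational function.

By [S, Prop. 1.8], $f(X|\tau)=1/(p;p)_\infty$. Thus $f(S|\tau)=1/(\kappa;\kappa)_\infty$. (For $N=1$ the same value follows from $\varphi=\Pi$, where all factors commute and the product telescopes.) Finally,
$$C(\tau)=\prod_{m\ge1}\Big(\frac{(qt^{-m-1})_\infty}{(qt^{-m})_\infty}\Big)^N=(q/t)_\infty^{-N}.$$
This proves (3). ∎

## 5. Proof of Theorem C

Let $\Omega=\{S\in\mathbb C^N:|S_1\cdots S_N|<1\}$ and $\delta=(1,\dots,1)$. The product $P$ is holomorphic on $\Omega$. We shall use that
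$$\sum_{\mu\ge0}\big|q^{Q(\mu)}S^\mu\big|\quad\text{converges locally uniformly on }\Omega. \tag{10}$$
To see this, write $\mu=l\delta+\mu'$ with $\min_k\mu'_k=0$. Then $S^\mu=\kappa^lS^{\mu'}$, and $Q(\mu)=Q(\mu')\ge\epsilon|\mu'|^2$ for some $\epsilon>0$ depending only on $N$.

Fix $0<r<r_0$. For a power series $h$, let $\|h\|_r$ be the sum of the absolute values of its terms when every variable equals $r$.

**Step 1: convergence near the origin.** The exponent of $q$ in (4) is nonnegative. Indeed, it equals
$$\tfrac12\sum_{\gamma,\gamma'}\min(b_\gamma/a_\gamma,\ b_{\gamma'}/a_{\gamma'})\,(a_\gamma\mu_\gamma,a_{\gamma'}\mu_{\gamma'}),$$
and both the kernel $\min$ and the Cartan form are positive semidefinite. The function $W$ is holomorphic on the polydisc of radius $r_0$, with $W(0)=1$. Hence
$$\|\varphi\|_r\le\prod_{a,b\ge1}\|W\|_{r^{a+b}}<\infty .$$
It follows that $K=\varphi(X|Y)W(Y)=\sum K_{\alpha\beta}X^\alpha Y^\beta$ satisfies $1\le\|K\|_r<\infty$.

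**Step 2: poles of the coefficients.** Write $\varphi=\sum_\mu\varphi_\mu(S)X^\mu$. Equation (9) says $\varphi=T_S\varphi$, where
$$T_S X^\nu=\sum_{\alpha,\beta}K_{\alpha\beta}\,q^{Q(\beta+\nu)}S^{\beta+\nu}X^{\alpha+\beta+\nu}.$$
So $(1-q^{Q(\mu)}S^\mu)\varphi_\mu$ is a combination, with polynomial coefficients, of the $\varphi_\nu$ with $\nu<\mu$. Hence the denominator of the rational function $\varphi_\mu$ divides
$$\prod_{0<\nu\le\mu}\big(1-q^{Q(\nu)}S^\nu\big). \tag{11}$$
On the other hand, (2) shows that each polar component of $\varphi_\mu$ lies in a hypersurface $q^ns_j/s_i=1$, with $i<j$ and $n\in\mathbb Z$. There are two cases.

* If $j\equiv i \pmod N$, the component has the form $\kappa=\text{const}$. It can occur in (11) only for $\nu\in\mathbb Z\delta$. Then $Q(\nu)=0$, so $|\kappa|=1$ and the component misses $\Omega$.
* Otherwise $s_j/s_i=S^\alpha$ with $Q(\alpha)=1$. So $\alpha$ is primitive and the hypersurface is irreducible. A factor of (11) vanishes on it only if $\nu=l\alpha$ and $q^{l^2-ln}=1$, that is, $l=n\ge1$. This zero is simple, and $P$ vanishes there.

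Therefore each $P(S)\varphi_\mu(S)$ is holomorphic on $\Omega$.

**Step 3: continuation in one set of variables.** Let $\Omega'$ be a relatively compact open subset of $\Omega$. By (10), $T_S$ is a holomorphic family of bounded operators on the Banach space of series in $X$ with norm $\|\cdot\|_r$. It preserves the subspace of series of order at least $d$. On that subspace its norm is at most
$$\|K\|_r\sup_{|\mu|\ge d}|q^{Q(\mu)}S^\mu| .$$
Choose $d$ so that this is at most $1/2$ on $\Omega'$.

Write $P(S)\varphi=h+h'$, where $h$ is the part of $X$-degree less than $d$. Then $(1-T_S)h'=T_Sh-h$. The right side has order at least $d$, and by Step 2 it is holomorphic with values in the Banach space. The equation has a unique formal solution of order at least $d$, and this solution is given by the convergent Neumann series.

Thus $P(S)\varphi(X|S)$ is holomorphic for $S\in\Omega$ and $|X_k|<r_0$. By bispectral duality, $P(X)\varphi(X|S)$ is holomorphic for $X\in\Omega$ and $|S_k|<r_0$.

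**Step 4: continuation in both sets.** Let $a_\mu(X,S)$ be the coefficient of $Y^\mu$ in
$$P(X)\varphi(X|Y)\,W(Y)\,\varphi(Y|S)P(S).$$
By Step 3 and Cauchy's estimates, $a_\mu$ is holomorphic on $\Omega\times\Omega$ and is $O(r^{-|\mu|})$ locally uniformly. By (9),
$$P(X)P(S)\varphi(X|S)=\sum_\mu q^{Q(\mu)}X^\mu S^\mu a_\mu(X,S).$$
By (10), the right side converges locally uniformly where $|p\kappa|<r^N$. Now let $r\to r_0$. The resulting domain is a complete Reinhardt domain, so the Taylor series converges on it. ∎

## 6. Proof of Theorem D

### 6.1. The partition function

We recall the definition from [A3, §1.2]. Put $[z]=z^{-1/2}-z^{1/2}$ and $[z]_n=\prod_{l=0}^{n-1}[q^lz]$. Let $\kappa_0$ and $b_k$ ($k\in\mathbb Z/N$) be parameters. Set $s_i=\kappa_0^i/b_i$, so that $S_k=\kappa_0b_k/b_{k+1}$. For partitions $\lambda,\nu$ put
$$\mathsf N^{(c)}_{\lambda,\nu}(z)=\prod_{\substack{\beta\ge\alpha\ge1\\ \beta-\alpha\equiv c}}[zq^{\lambda_{\beta+1}-\nu_\alpha}\kappa_0^{\beta-\alpha}]_{\lambda_\beta-\lambda_{\beta+1}}\prod_{\substack{\beta\ge\alpha\ge1\\ \beta-\alpha\equiv-c-1}}[zq^{\lambda_\alpha-\nu_\beta}\kappa_0^{\alpha-\beta-1}]_{\nu_\beta-\nu_{\beta+1}},$$
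with congruences modulo $N$. Identify $N$-tuples of partitions with $\Theta$ by $\lambda^{(i)}_{k-i+1}=m_{ik}$. Then
$$\psi=\sum_{\theta\in\Theta}\ \prod_{i,j=1}^N\frac{\mathsf N^{(j-i)}_{\emptyset,\lambda^{(j)}}\!\big(\frac{q\kappa_0b_{i-1}}{d_{i-1}b_j}\big)\ \mathsf N^{(j-i)}_{\lambda^{(i)},\emptyset}\!\big(\frac{\bar d_jb_i}{b_j}\big)}{\mathsf N^{(j-i)}_{\lambda^{(i)},\lambda^{(j)}}(b_i/b_j)}\ \prod_{k=1}^N\Big(\sqrt{\tfrac{d_k\bar d_k}{qS_k}}\,Z_k\Big)^{\mu_k(\theta)}.$$

Put $c^0(\theta|S)=\lim_{t\to0}(t/q)^{|\mu(\theta)|}c(\theta|S)$.

**Lemma 5.** *We have $\psi=q^{Q(\vartheta)/2}\chi$, where*
$$\chi=\sum_{\theta\in\Theta}Z^{\mu(\theta)}c^0(\theta|S)\prod_{k=1}^N\prod_{i\le k}\Big(-\frac{s_i}{s_k}\Big)^{m_{ik}}q^{-\binom{m_{ik}}2}\Big(\frac{d_ks_k}{s_i}\Big)_{m_{ik}}\Big(\frac{\bar d_ks_k}{s_i}\Big)_{m_{ik}}. \tag{12}$$

*Proof.* Write $\mu=\mu(\theta)$. Let $1-v$ run over the factors in the denominator of $c(\theta|S)$ that come from the first product in (1). Let $1-v'$ run over those that come from the second. There are $|\mu|$ of each kind, and
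$$c^0=\prod(1-v)^{-1}\prod(1-1/v')^{-1}.$$

*The denominator.* In the first product of $\mathsf N_{\lambda^{(i)},\lambda^{(j)}}$, put $k=i+\beta$ and take $k-\alpha$ as the representative of $j$ modulo $N$. These products together give $\prod[v']$. In the second product of $\mathsf N_{\lambda^{(j)},\lambda^{(i)}}$, put $k=i+\beta$ and take $k-\alpha+1$ as the representative of $j$. These give $\prod[1/v]$. So the reciprocal of the denominator in $\psi$ is $c^0\,(\prod v/\prod v')^{1/2}$.

From (1),
$$\frac{\prod v}{\prod v'}={\prod_{i<k}}'\Big(q^{\,k-i+m_{ik}-m_{kk}+\sum_{i\le j<k}\theta_{jk}}\ \frac{s_k}{s_i}\Big)^{\theta_{ik}}.$$
Put $n_k=\sum_i\theta_{ik}$. Then $n_k-m_{kk}=\mu_{k-1}-\mu_k$, and
$$\sum_k\theta_{ik}m_{ik}=\tfrac12\Big(m_{ii}^2-\sum_k\theta_{ik}^2\Big),\qquad \sum_{i\le j<k}\theta_{ik}\theta_{jk}=\tfrac12\Big(n_k^2+\sum_i\theta_{ik}^2\Big).$$
Summing over one period gives $\prod v/\prod v'=q^{|\mu|+Q(\mu)}S^\mu$.

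*The numerator.* In the two kinds of numerator factor that involve $\lambda^{(i)}$, fix $k=i+\beta-\alpha$. The products over $\beta$ telescope to
$$[\bar d_ks_k/s_i]_{m_{ik}}\qquad\text{and}\qquad[q^{1-m_{ik}}s_i/d_ks_k]_{m_{ik}}=(-1)^{m_{ik}}[d_ks_k/s_i]_{m_{ik}}.$$
Now use $[z]_m=z^{-m/2}q^{-m(m-1)/4}(z)_m$ and multiply all factors. The square roots cancel except for $q^{Q(\mu)/2}$. ∎

### 6.2. Reduction to finite type

We use alphabet II. Put
$$\rho_l(z)=-z(1-u_l/z)(1-\bar u_l/z),\qquad r^0_k(\eta|s)=\lim_{t\to0}(t/q)^{\sum_i(k-i)\eta_i}\,r_k(\eta|s).$$
Let $\chi_I$ be the product (6) with the weights
$$\mathsf r_k(\eta|s)=r_k^0(\eta|s)\prod_{i\le l<k}\ \prod_{a=0}^{\eta_i-1}\rho_l(q^{-a}s_i). \tag{13}$$
We have
$$X_l\,\rho_l(q^{-a}s_i)=-q^{-a}Z_l\,\frac{s_i}{s_l}\Big(1-q^ad_l\frac{s_l}{s_i}\Big)\Big(1-q^a\bar d_l\frac{s_l}{s_i}\Big),$$
and $r^0_k$ is divisible by $\prod_{i\le l<k}(s_l/s_i)^{\eta_i}$. So each summand is a power series in the letters. The family is factorizing by the block argument of §3.

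Apply Lemma 3. For fixed $i\le l$, the factors $\rho_l$ from the columns $k>l$ combine to $\prod_{a=0}^{m_{il}-1}\rho_l(q^{-a}s_i)$. Hence the fold of $(\chi_I)$ is the series $\chi$ in (12).

Define the commutative series
$$\mathsf l_k=\frac1{(Z_k)_\infty},\qquad \mathsf c_k=\frac1{(d_kZ_k)_\infty(\bar d_kZ_k)_\infty},\qquad \mathsf a_k=(d_k\bar d_kZ_k)_\infty .$$
For $I=[i,j]$ put $\mathsf L_I=\mathsf l_i*\cdots*\mathsf l_{j-1}$, and define $\mathsf C_I$ and $\mathsf A_I$ in the same way. These are factorizing families.

The $k$-th factors involve only $s_k$, $x_k$, $x_{k+1}$ and central variables. So neither these ordered products nor the map $\pi$ introduces a power of $q$. The three folds are therefore the commutative products over $k\in\mathbb Z/N$. By (5), left $*$-multiplication by them is $\mathcal A_L^{-1}$, $\mathcal A_C$ and $\mathcal A_R$ respectively. Moreover $\mathsf g=q^{Q(\vartheta)}\mathsf T$ on $\bar A$.

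**Proposition 6.** *For every interval $I$,*
$$\mathsf L_I*\chi_I=\mathsf C_I*\mathsf A_I*\mathsf g(\chi_I).$$

Granting this, Theorem 2 and Lemma 4 give
$$\mathcal A_L^{-1}\chi=\mathcal A_C\,\mathcal A_R\,q^{Q(\vartheta)}\,\mathsf T\chi .$$
By Lemma 5, this is Theorem D.

### 6.3. Proof of Proposition 6

By translation we may take $I=[1,n]$, and we write $\chi_n,\mathsf L_n,\mathsf C_n,\mathsf A_n$. We work with series $\sum_\mu X^\mu a_\mu(s)$ whose coefficients are rational in $s$. In this subsection all products are operator products, and we omit $*$. Put $E(z)=\sum_mz^m/(q)_m=1/(z)_\infty$.

**Automorphisms.** For a nonzero rational function $\rho(z)$, let $M_k^\rho$ be the automorphism that fixes every $s_i$, fixes $x_i$ for $i>k$, and sends
$$x_i^{-1}\mapsto x_i^{-1}\rho(s_i)\qquad(i\le k).$$
These automorphisms commute with each other and with $\mathsf g$, and $M_k^\rho M_k^{\rho'}=M_k^{\rho\rho'}$. On series in $X_1,\dots,X_{n-1}$ we have $\mathsf g=M_n^{1/z}$. Put $\mathsf M_n=M_1^{\rho_1}\cdots M_n^{\rho_n}$.

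**The Toda series.** Let $J_n$ be the product (6) on $[1,n]$ with weights $r^0_k$, and put $R=J_n^{-1}J_{n+1}$. Formula (13) says that
$$\chi_{n+1}=\chi_n\,\mathsf M_n(R). \tag{14}$$

In (8), replace each $X_k$ and $Y_k$ by $(t/q)X_k$ and $(t/q)Y_k$, and let $t\to0$. The three factors in the bracket tend to $J_n(X|0)=\prod_{k<n}E(X_k)$, to $1$, and to $J_n(Y|S)$. This gives the known fermionic recursion (cf. [BF])
$$J_n=E(X_1)\cdots E(X_{n-1})\,\mathsf g(J_n). \tag{15}$$

Setting $s_{n+1}=0$ in (15) for $n+1$ gives $J_n\,R|_{s_{n+1}=0}=E(X_n)J_n$. Comparing the terms linear in $x_{n+1}$, we obtain
$$J_n^{-1}X_nJ_n=\sum_{i\le n}\frac{x_{n+1}}{x_i}\,h_i(s)$$
for some rational functions $h_i$. Define
$$D[\rho]=M_n^\rho\big(J_n^{-1}X_nJ_n\big)=\sum_{i\le n}\frac{x_{n+1}}{x_i}\,h_i(s)\rho(s_i).$$
The point is that $D[\rho]$ is linear in $\rho$. (Operators of this kind appear in the quantum $Q$-system [DK1].)

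By (15), $\mathsf g(J_n)D[1]=X_n\mathsf g(J_n)$. Applying $M_n^z$ gives the second of the relations
$$J_nD[1]=X_nJ_n,\qquad J_nD[z]=X_ns_nJ_n. \tag{16}$$
Using (15) for $n$ and for $n+1$ also gives
$$R\,\mathsf g(R)^{-1}=J_n^{-1}E(X_n)J_n=E(D[1]). \tag{17}$$

**Factorization.** By (16), $D[1]D[z]=qD[z]D[1]$. The noncommutative $q$-binomial theorem says that $E(a+b)=E(a)E(b)$ when $ba=qab$. Hence $E(D[u-z])=E(D[-z])E(D[u])$ for any scalar $u$. Applying $M_n^\rho$ gives
$$E\big(D[(u-z)\rho]\big)=E\big(D[-z\rho]\big)\,E\big(D[u\rho]\big).$$
Use this with $u=u_n$ and $\rho=1-\bar u_n/z$. Then use it on the two resulting factors, with $u=\bar u_n$ and with $\rho=1$ and $\rho=-u_n/z$ respectively. We obtain
$$E(D[\rho_n])=E(-D[z])\;E(\bar u_nD[1])\;E(u_nD[1])\;E(-u_n\bar u_nD[1/z]). \tag{18}$$

**Intertwining relations.** By (14), $\chi_n=U\,\mathsf M_{n-1}(J_n)$, where $U=\chi_{n-1}\mathsf M_{n-1}(J_{n-1})^{-1}$, or $U=1$ if $n=1$. The element $U$ involves only the $x_i,s_i$ with $i<n$. So it commutes with $X_n$ and $s_n$, both of which are fixed by $\mathsf M_{n-1}$. Hence (16) gives
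$$\chi_n\,\mathsf M_{n-1}(D[1])=X_n\chi_n,\qquad \chi_n\,\mathsf M_{n-1}(D[z])=X_ns_n\chi_n. \tag{19}$$
Applying $M_n^{1/z}$ to the first relation gives
$$\mathsf g(\chi_n)\,\mathsf M_{n-1}(D[1/z])=X_ns_n^{-1}\,\mathsf g(\chi_n). \tag{20}$$

**Induction.** Put $H_n=\chi_n\,\mathsf g(\chi_n)^{-1}$. We must show that $H_n=\mathsf L_n^{-1}\mathsf C_n\mathsf A_n$. This is trivial for $n=1$. By (14) and (17),
$$H_{n+1}=\chi_n\ \mathsf M_{n-1}\big(E(D[\rho_n])\big)\ \mathsf g(\chi_n)^{-1}.$$
Insert (18). Move its first three factors to the left by (19), and its last factor to the right by (20). This gives
$$H_{n+1}=E(-X_ns_n)\,E(\bar u_nX_n)\,E(u_nX_n)\ H_n\ E(-u_n\bar u_nX_ns_n^{-1}).$$

We have $(X_ns_n^{\pm1})^m=q^{\mp\binom m2}X_n^ms_n^{\pm m}$. Euler's expansion $(z)_\infty=\sum_m(-z)^mq^{\binom m2}/(q)_m$ then shows that
$$E(-X_ns_n)^{-1}=\mathsf l_n,\qquad E(-u_n\bar u_nX_ns_n^{-1})=\mathsf a_n .$$
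Thus $H_{n+1}=\mathsf l_n^{-1}\mathsf c_nH_n\mathsf a_n$. Since $\mathsf c_n$ commutes with $\mathsf L_n$ and $\mathsf C_n$, the induction hypothesis gives
$$H_{n+1}=(\mathsf L_n\mathsf l_n)^{-1}(\mathsf C_n\mathsf c_n)(\mathsf A_n\mathsf a_n)=\mathsf L_{n+1}^{-1}\mathsf C_{n+1}\mathsf A_{n+1}.$$
Expanding the rational coefficients in $S$ proves Proposition 6, and with it Theorem D. ∎
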